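\documentclass{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dT}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}
\allowdisplaybreaks

\title[Quenched decay of correlations from non-zero exponents]{Quenched exponential decay of correlations for random maps with diffusive noise and non-zero Lyapunov exponents}
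\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study i.i.d.\ compositions of $C^2$ maps of a compact manifold of any dimension, with bounded transition densities and an aperiodic stationary measure. The maps may be dissipative, non-invertible and have critical points. We show that if some Lyapunov exponent is positive and none is zero, then quenched weak mixing implies quenched exponential decay of correlations. For additive noise, weak mixing is automatic unless the map preserves a linear foliation. In particular, a positive Lyapunov exponent forces exponential decay for noisy circle maps and noisy H\'enon maps.
\end{abstract}

\maketitle

\section{Introduction}

Noise often makes it possible to prove that a map is chaotic when the deterministic question is out of reach. What one usually proves is that a Lyapunov exponent is positive, as for multimodal circle maps \cite{LS,BY} and for standard and H\'enon-like maps \cite{BXY1,BXY2}. For random diffeomorphisms with absolutely continuous noise, Ledrappier and Young \cite{LY} showed that this already makes the sample measures $\mu_\omega$ into SRB measures. It is natural to ask whether the exponents also control the speed of mixing for a typical realisation $\omega$ of the noise, that is, the size of
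\begin{equation}\label{eq:corr}
\int\phi\circ f^n_\omega\;\psi\dd m-\int\phi\dd\mu_{\theta^n\omega}\int\psi\dd m .
\end{equation}

There are two established ways to estimate \eqref{eq:corr}. The first is to build a random Young tower \cite{BBM,ABRV}. Castro and Tenaglia \cite{CT} did so for predominantly expanding circle maps $\alpha\xi(x+\omega_0)+a$, with $\alpha$ large and noise amplitude above $\alpha^{c-1}$, and deduced exponential decay. Lamb, Tenaglia and Turaev \cite{LTT} removed predominant expansion. They construct towers with exponential tails for maps with diffusive noise that expand on average in every direction, and they leave the mixing of these towers open.

The second way is to study two orbits driven by the same noise \cite{BS,DKK,BCG}. It requires the noise to act non-degenerately on pairs of points and on tangent directions. DeWitt and Dolgopyat \cite{DD1,DD2} allow singular noise, for volume-preserving diffeomorphisms that expand or co-expand on average. See \cite{BO} for dissipative diffeomorphisms under an effective expansion condition.

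In this paper we show that non-zero exponents suffice. We assume that the noise smooths the motion of \emph{one} point and that the stationary measure is hyperbolic. Then the weakest form of quenched mixing implies exponential decay (Theorem~\ref{thmA}). For additive noise we show that this weak form can fail only for a rigid algebraic reason (Theorem~\ref{thmB}). There is no restriction on the dimension or on the size of the noise. We assume no cone field, domination, invariant volume, irreducibility of the derivative, or tail estimate. To our knowledge, this is the first such result that allows contracting directions, and the first that gives exponential decay for general noisy circle maps with a positive exponent.

The proof uses neither towers nor function spaces. We write \eqref{eq:corr} as an integral over pairs of orbits. When two orbits come close at a moment of good hyperbolicity, which we call a \emph{meeting time}, shadowing lets them exchange their futures. This reverses the sign of the integrand and almost preserves volume. Each meeting time therefore cancels a definite fraction of the integral. A surgery on orbits then shows that meeting times have positive density outside an exponentially small set, using only large deviations for a single orbit.

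Several ideas are borrowed. Cancellation by switching paths goes back to Karlin and McGregor \cite{KM}, and removing mass in stages is modelled on Young's coupling \cite{Yo}. The surgery follows the counting in Kesten's pattern theorem \cite{Ke}. Shadowing by Green functions is as in Palmer \cite{Pa}. The appendix uses the non-random filtration of Furstenberg and Kifer \cite{FK}.

The paper has six sections and one appendix. Section~\ref{sec:main} describes the model and states the results. Section~\ref{sec:meet} introduces meeting times, and Section~\ref{sec:path} contains the two pathwise estimates. Theorem~\ref{thmA} is proved in Section~\ref{sec:decay}, and Theorem~\ref{thmB} and the corollaries in Section~\ref{sec:add}. The appendix proves the large deviation estimates.

\section{Main results}\label{sec:main}

\subsection{The model}

Let $M$ be a closed Riemannian manifold of dimension $d$, with volume $m$. Let $(\Omega_0,\nu)$ be a standard probability space, and let $f_{\omega_0}:M\to M$, $\omega_0\in\Omega_0$, be a measurable family of maps with uniformly bounded $C^2$ norms. Put $(\Omega,\PP)=(\Omega_0,\nu)^{\Z}$, let $\theta$ be the shift, and write $f^n_\omega=f_{\omega_{n-1}}\circ\dots\circ f_{\omega_0}$. Let $\mathsf P(x,\cdot)$ be the law of $f_{\omega_0}(x)$. We fix a non-empty open set $U\subset M$ with $f_{\omega_0}(U)\subset U$ for all $\omega_0$, for instance $U=M$, and assume:
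\begin{itemize}
\item[(H1)] \textbf{Diffusive noise.} The measures $\mathsf P(x,\cdot)$, $x\in U$, have uniformly bounded densities with respect to $m$.
\item[(H2)] \textbf{Non-flat critical set.} $\int_U\E|\det Df_{\omega_0}|^{-s}\dd m<\infty$ for some $s>0$.
\item[(H3)] \textbf{Aperiodicity.} $\sup_{x\in U}\|\mathsf P^n(x,\cdot)-\mu\|_{TV}\to0$ for some probability measure $\mu$.
\end{itemize}
Hypothesis (H3) says that $U$ carries a single stationary measure and that it is aperiodic. It concerns only the averaged motion. Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents of $\mu$, which are finite by (H1) and (H2). Let $u$ be the number of positive ones. We call $\mu$ \emph{hyperbolic} if $u\ge1$ and no exponent is zero.

The system is \emph{quenched weakly mixing} if, for all Lipschitz $\phi,\psi$,
\begin{equation}\label{eq:wm}
\lim_{N\to\infty}\frac1N\sum_{n<N}\E\left|\int\phi\circ f^n_\omega\;\psi\dd\mu-\int\phi\circ f^n_\omega\dd\mu\int\psi\dd\mu\right|=0 .
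\end{equation}
Since $\mu$ is stationary, \eqref{eq:wm} then extends to bounded measurable $\phi,\psi$.

We say that the noise is \emph{additive} if the following holds. We have $M=\mathbb T^d$ and $f_{\omega_0}=f+\omega_0$. The law $\nu$ has a bounded density, which is positive on a connected open set $O$ and zero elsewhere. The closure of $f(U)+O$ lies in $U$. Hypothesis (H1) is then automatic.

In this case, an \emph{invariant linear foliation of dimension $p$} is a locally constant field $H$ of $p$-dimensional subspaces of $\R^d$, defined on a non-empty open set $\mathcal V\subset U$, such that
\[
f(x)+O\subset\mathcal V\quad\text{and}\quad Df(x)H(x)=H(f(x)+t)\quad\text{for all }t\in O,
\]
whenever $x\in\mathcal V$ and $\det Df(x)\ne0$.

\subsection{Main results}

We write $\|\cdot\|_\Lip$ for the sum of the supremum norm and the Lipschitz constant.

\begin{mtheorem}\label{thmA}
Assume \textup{(H1)--(H3)} and that $\mu$ is hyperbolic. The following are equivalent.
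\begin{itemize}
\item[(a)] The system is quenched weakly mixing.
\item[(b)] There are probability measures $\mu_\omega$ with $(f_{\omega_0})_*\mu_\omega=\mu_{\theta\omega}$ and $\E\mu_\omega=\mu$, a constant $\gamma>0$ and $C\in L^2(\PP)$ with the following property. For almost every $\omega$, all $n\ge0$ and all Lipschitz $\phi,\psi$, each of the quantities
\begin{gather}
\left|\int\phi\circ f^n_\omega\;\psi\dd m-\int\phi\dd\mu_{\theta^n\omega}\int\psi\dd m\right|,\qquad
\left|\int\phi\circ f^n_{\theta^{-n}\omega}\;\psi\dd m-\int\phi\dd\mu_{\omega}\int\psi\dd m\right|,\label{eq:b1}\\
\left|\int\phi\circ f^n_\omega\;\psi\dd\mu_\omega-\int\phi\dd\mu_{\theta^n\omega}\int\psi\dd\mu_\omega\right|\label{eq:b2}
\end{gather}
is at most $C(\omega)e^{-\gamma n}\|\phi\|_\Lip\|\psi\|_\Lip$. In \eqref{eq:b1}, $\psi$ is assumed to vanish outside $U$.
\end{itemize}
If these hold and $u=d$, then $\mu_\omega\ll m$, and the bound on \eqref{eq:b1} holds for bounded measurable $\phi$, with $\|\phi\|_\infty$ in place of $\|\phi\|_\Lip$.
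\end{mtheorem}

\begin{mtheorem}\label{thmB}
Assume that the noise is additive, that \textup{(H2)} and \textup{(H3)} hold, and that $\mu$ is hyperbolic. If $f$ has no invariant linear foliation of dimension $p$ with $u\le p<d$, then \textup{(b)} holds. In particular, \textup{(b)} holds whenever all exponents are positive.
\end{mtheorem}

\begin{mcorollary}\label{corC}
Let $f$ be a $C^2$ circle map with non-degenerate critical points, and let $\omega_0$ be uniform on $[-\varepsilon,\varepsilon]$, where $\varepsilon>0$ is arbitrary. Let $f_{\omega_0}(x)$ be $f(x)+\omega_0$ or $f(x+\omega_0)$. Suppose that there is a unique stationary measure, that its support is connected, and that its Lyapunov exponent is positive. Then the sample measures are absolutely continuous, and both quantities in \eqref{eq:b1} are at most $C(\omega)e^{-\gamma n}\|\phi\|_\infty\|\psi\|_\Lip$, with $C\in L^2(\PP)$.
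\end{mcorollary}

This is the decay estimate of \cite{CT}, with no assumption of predominant expansion. For $f=\alpha\xi+a$, Blumenthal and Yang \cite{BY} verify the hypotheses for $\varepsilon\ge\alpha^{-(2k+1)(1-\delta)}$, provided that $\alpha$ is large and the critical orbits stay a fixed distance away from the critical set for $k$ iterates. Exponential decay therefore holds throughout their range.

\begin{mcorollary}\label{corD}
Let $f(x,y)=(1-ax^2+y,\,bx)$ with $a\ne0$ and $0<|b|\le1$. Consider additive noise on a bounded trapping region $U\subset\R^2$ on which \textup{(H3)} holds. If $\lambda_1>0$, then \textup{(b)} holds.
\end{mcorollary}

\begin{remark}
Condition (a) is not automatic. Take $f(x,y)=(2x,g(y))$ with noise uniform on $\mathbb T^2$, where the circle diffeomorphism $g$ commutes with the half turn and with no other non-trivial rotation. The exponents are $\log2$ and $\int\log g'<0$, but the second coordinates synchronise only modulo $1/2$ \cite{An}. We do not treat zero exponents, and we give no explicit value for $\gamma$.
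\end{remark}

\subsection{Framed orbits}\label{sec:frames}

The proofs rest on a finite-time version of the Oseledets splitting. Fix integers $1\le u<D$ and a number $\Gamma\ge1$. Let $\kappa$ be large in terms of $D$ and $\Gamma$, and put $B=\kappa^\Gamma$. Let $F_j:\R^D\to\R^D$ be any $C^2$ maps whose first and second derivatives are bounded by $B$. An \emph{orbit} is a sequence with $x_{j+1}=F_j(x_j)$. We identify an orbit on $[0,n]$ with its initial point. Intervals of times are intervals of integers.

A \emph{chain} on $[0,n]$ or on $\Z$ consists of points $x_j$, matrices $A_j$ with $\|A_j\|\le2B$, and projections $P_j$ of rank $u$. We require that $P_{j+1}A_j=A_jP_j$ and that $A_j$ is injective on $E^u_j=\operatorname{ran}P_j$. We write $E^s_j=\ker P_j$ and $A^{j,i}=A_{i-1}\cdots A_j$. The pair $(x_j,P_j)$ is the \emph{state} at time $j$, and the distance between two states is $|x-x'|+\|P-P'\|$. A chain is a \emph{framed orbit} if $(x_j)$ is an orbit and $A_j=DF_j(x_j)$.

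The \emph{cost} $c_j$ is the least non-negative number such that
\[
\|A_j|_{E^s_j}\|\le\kappa^{c_j-1}\quad\text{and}\quad\|(A_j|_{E^u_j})^{-1}\|\le\kappa^{c_j-1}.
\]
We put $J_j=|\det(A_j|_{E^u_j})|$. At the last time of a finite chain we set instead
\[
c_n=\log^+_\kappa(\|P_n\|/5B),\qquad J_n=|\det(\Pi|_{E^u_n})|,
\]
where $\Pi$ is the orthogonal projection onto $(E^s_n)^\perp$. Costs are zero outside the time interval. A time $t$ is \emph{$\epsilon$-good} if
\[
\sum_{|j-t|\le k}c_j\le\epsilon k\quad\text{for all }k\ge1 .
\]
By the covering lemma for intervals, at most $6\epsilon^{-1}\sum_jc_j$ times fail to be $\epsilon$-good.

Let $V,V'$ be subspaces of dimensions $u$ and $D-u$. An orbit on $[0,n]$ is \emph{framed by $(V,V')$} if $A^{0,n}V\oplus V'=\R^D$. It then has a unique frame with $E^u_0=V$ and $E^s_n=V'$. Its \emph{weight} is
\[
W(x)=|\det(\Pi A^{0,n}|_V)|^{-1}=\prod_{j=0}^nJ_j^{-1}.
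\]
Let $\mathcal O(a,b)$ be the countable set of framed orbits with \emph{boundary data} $x_0\in a+V$ and $\Pi x_n=b$, where $a\in V^\perp$. For $\Phi\ge0$ vanishing on unframed orbits, the area formula gives
\begin{equation}\label{eq:area}
\int\Phi(x)\dd x_0=\iint\sum_{x\in\mathcal O(a,b)}W(x)\Phi(x)\dd a\dd b .
\end{equation}

\section{Meeting times}\label{sec:meet}

Sections~\ref{sec:meet} and~\ref{sec:path} are deterministic. In them, $C$ denotes constants of the form $\kappa^N$, and $\delta_*,\delta_0,\delta_1,\dots$ denote constants of the form $\kappa^{-N}$, where \emph{$N$ depends only on $D$ and $\Gamma$}. We set
\[
\epsilon_*=\frac1{1000\,\Gamma},\qquad\epsilon_1=\frac{\epsilon_*}{100},\qquad\epsilon_2=\frac{\epsilon_1}4,\qquad\epsilon_3=\frac{\epsilon_1}{100}.
\]
Given a non-empty set $T$ of times, we write $\dT j=\dist(j,T)$.

\subsection{Technical lemmas}

The \emph{Green function} of a chain is
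\[
G(i,j)=A^{j,i}(1-P_j)\quad(i\ge j),\qquad G(i,j)=-(A^{i,j}|_{E^u_i})^{-1}P_j\quad(i<j).
\]
On $[0,n]$, the sequence $v_i=\sum_jG(i,j)w_j$ is the unique solution of
\begin{equation}\label{eq:bvp}
v_{j+1}-A_jv_j=w_{j+1},\qquad v_0-w_0\in E^u_0,\qquad v_n\in E^s_n .
\end{equation}

\begin{lemma}\label{lem:green}
If $j$ is not the last time and $c_j\le1/2$, then $\|P_j\|\le4B$. If all times in $T$ are $\epsilon_*$-good, then for all $i,j$,
\[
c_j\le(\dT j+1)/100,\qquad\|G(i,j)\|\le C\kappa^{-|i-j|/2+\dT j/100}.
\]
\end{lemma}

\begin{proof}
If $c_j\le1/2$, then unit vectors $v\in E^u_j$ and $w\in E^s_j$ satisfy $2B|v-w|\ge\kappa^{1/2}-\kappa^{-1/2}\ge1$. Hence $\|P_j\|\le4B$. If $c_j>1/2$, the identity $P_j=(A_j|_{E^u_j})^{-1}P_{j+1}A_j$ gives $\|P_j\|\le\kappa^{3\Gamma c_j}\|P_{j+1}\|$.

The total cost between $j$ and $i$ is at most $\epsilon_*(\dT j+|i-j|+1)$, which gives the bound on $c_j$. It also shows that a run of costs above $1/2$ starting at $j$ has length at most $\dT j+1$. The cost of this run, together with that of the next time, is thus at most $2\epsilon_*(\dT j+1)$. Therefore $\|P_j\|\le5B\kappa^{6\Gamma\epsilon_*(\dT j+1)}$. Finally, $\|1-P_j\|=\|P_j\|$, so
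\[
\|G(i,j)\|\le\|P_j\|\,\kappa^{-|i-j|+\epsilon_*(\dT j+|i-j|+1)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:shadow}
There is $\delta_*$ such that the following holds for $0\le\delta\le\delta_*^2$. Consider a chain on $[0,n]$ and a set $T$ of $\epsilon_*$-good times such that
\[
|F_j(x_j)-x_{j+1}|+\|DF_j(x_j)-A_j\|\le\delta\,\mathbf 1_T(j+1).
\]
Then there is exactly one orbit $x'$ with $x'_0\in x_0+E^u_0$, $x'_n\in x_n+E^s_n$ and $|x'_j-x_j|\le\delta_*\kappa^{-\dT j/4}$ for all $j$. It is framed by $(E^u_0,E^s_n)$, and
\begin{equation}\label{eq:shadow}
|x'_j-x_j|\le C\delta\kappa^{-\dT j/4},\qquad
\|P'_j-P_j\|+|c'_j-c_j|+|\log(J'_j/J_j)|\le C\delta\kappa^{-\dT j/10}.
\end{equation}
\end{lemma}

\begin{proof}
Write $x'=x+v$. By \eqref{eq:bvp} we must solve $v=G\mathcal N(v)$, where $\mathcal N(v)_0=0$ and $\mathcal N(v)_{j+1}=F_j(x_j+v_j)-x_{j+1}-A_jv_j$. Use the norm $\|v\|=\sup_j\kappa^{\dT j/4}|v_j|$. From Lemma~\ref{lem:green} and $\dT j\ge\dT i-|i-j|$ we obtain
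\[
\|G\mathcal N(0)\|\le C\delta,\qquad\|G\mathcal N(v)-G\mathcal N(\bar v)\|\le C(\delta+\|v\|+\|\bar v\|)\|v-\bar v\|.
\]
So $G\mathcal N$ is a contraction of the ball of radius $\delta_*$, and its fixed point has norm at most $C\delta$.

Put $R_k=DF_k(x'_k)-A_k$, so that $\|R_k\|\le C\delta\kappa^{-\dT k/4}$. Consider the equation
\[
G'(i,j)=G(i,j)+\sum_kG(i,k+1)R_kG'(k,j)
\]
in the norm $\|G'\|_*=\sup\kappa^{|i-j|/3-\dT j/100}\|G'(i,j)\|$. The sum on the right is at most
\[
C\delta\|G'\|_*\,\kappa^{-|i-j|/3+\dT j/100}\sum_k\kappa^{-|i-k|/6-\dT k/7}\le C\delta\|G'\|_*\,\kappa^{-|i-j|/3+\dT j/100-\dT i/7}.
\]
Hence there is a solution with $\|G'\|_*\le C$. It solves \eqref{eq:bvp} for the matrices $DF_k(x'_k)$, with the same boundary subspaces and arbitrary data. That linear system is square, so it is uniquely solvable. This means that $x'$ is framed and that $G'$ is its Green function.

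Taking $i=j$ gives $\|P'_j-P_j\|\le C\delta\kappa^{-(1/7-1/100)\dT j}$. The singular values whose product is $J_j$ are at least $C^{-1}\kappa^{-c_j}\ge C^{-1}\kappa^{-\dT j/100}$. The norm $\|A_j|_{E^s_j}\|$ affects $c_j$ only when it exceeds $\kappa^{-1}$. So \eqref{eq:shadow} follows.
\end{proof}

\begin{lemma}\label{lem:glue}
There is $\delta_0$ with the following property. Concatenate segments of framed orbits at the times of a set $T\subset[1,n-1]$. Suppose that the two states at each junction are within $\delta\le\delta_0$ of each other, and that each $t\in T$ is $\epsilon_*/2$-good for the concatenated costs. Then the conclusions of Lemma~\ref{lem:shadow} hold for the concatenated data.
\end{lemma}

\begin{proof}
Let $P$ and $P'$ be the incoming and outgoing projections at $t\in T$. By Lemma~\ref{lem:green}, $\|P'\|\le4B$. The matrix
\begin{equation}\label{eq:R}
R=P'P+(1-P')(1-P)=1+(P'-P)(2P-1)
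\end{equation}
satisfies $RP=P'R$ and $\|R-1\|\le C\delta$. Replacing each $A_{t-1}$ by $RA_{t-1}$ produces a chain, and changes $c_{t-1}$ and $\log J_{t-1}$ by at most $C\delta$. Now apply Lemma~\ref{lem:shadow}.
\end{proof}

\begin{lemma}\label{lem:local}
Let $t$ be $\epsilon_*$-good for two chains whose time intervals contain $[t-h,t+h]$. If $\|A_j-A'_j\|\le\delta$ for $t-h\le j<t+h$, then $\|P_t-P'_t\|\le C(\delta+\kappa^{-h/2})$.
\end{lemma}

\begin{proof}
Variation of constants gives
\begin{align*}
(1-P'_t)P_t&=-G'(t,t-h)G(t-h,t)+\sum_{t-h\le j<t}G'(t,j+1)(A'_j-A_j)G(j,t),\\
P'_t(1-P_t)&=-G'(t,t+h)G(t+h,t)+\sum_{t\le j<t+h}G'(t,j+1)(A_j-A'_j)G(j,t).
\end{align*}
The difference of the left-hand sides is $P_t-P'_t$. Apply Lemma~\ref{lem:green} with $T=\{t\}$.
\end{proof}

\subsection{Meeting times}

Fix $n$ and $(V,V')$. For a pair $z=(x,y)$ of framed orbits, put
\[
c_j(z)=c_j(x)+c_j(y),\qquad J_j(z)=J_j(x)J_j(y),\qquad W(z)=W(x)W(y),
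\]
and let $d_j(z)$ be the distance between the two states at time $j$. All these quantities are symmetric in $x$ and $y$.

\begin{definition}
A time $t\in[1,n-1]$ is an \emph{$(\epsilon,\delta)$-meeting time} of $z$ if it is $\epsilon$-good for the costs $c_j(z)$ and $d_t(z)\le\delta$.
\end{definition}

Let $S$ be a set of $(\epsilon_*/2,\delta)$-meeting times, with $\delta\le\delta_0$. Form the two concatenations that start along $x$ and along $y$, and change from one orbit to the other at each time in $S$. Lemma~\ref{lem:glue} turns them into a pair $z^S$ of framed orbits. By \eqref{eq:shadow},
\begin{equation}\label{eq:switch}
|c_j(z^S)-c_j(z)|+|d_j(z^S)-d_j(z)|+|\log(J_j(z^S)/J_j(z))|\le C\delta\kappa^{-\dist(j,S)/10}.
\end{equation}
We call $\sigma_tz=z^{\{t\}}$ the \emph{switch} at $t$. It changes the boundary data $(a,b),(a',b')$ into $(a,b'),(a',b)$.

\begin{lemma}\label{lem:cube}
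If $\delta_1$ is small enough and $T$ is a set of $(\epsilon_*/4,2\delta_1)$-meeting times of $z$, then $\sigma_t(z^S)=z^{S\triangle\{t\}}$ for all $S\subset T$ and $t\in T$.
\end{lemma}

\begin{proof}
By \eqref{eq:switch}, $t$ is an $(\epsilon_*/2,C\delta_1)$-meeting time of $z^S$, so the left-hand side is defined. Both sides have the same boundary data. Both lie within $C\delta_1\kappa^{-\dT j/4}$ of the concatenations defined by $S\triangle\{t\}$. They coincide by the uniqueness in Lemma~\ref{lem:glue}.
\end{proof}

\section{Pathwise estimates}\label{sec:path}

Let $K\subset\R^D$ be a bounded Borel set, let $K'$ be its $1$-neighbourhood, and let $|\cdot|$ and $\mathrm dz$ denote Lebesgue measure. Given $\delta_2$ and a set $\mathcal T\subset[1,n-1]$, let $N(z)$ be the number of $(\epsilon_2,\delta_2)$-meeting times of $z$ in $\mathcal T$. We put $N(z)=0$ if one of the orbits is not framed.

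\subsection{Cancellation}

\begin{proposition}\label{prop:cancel}
There are $\delta_2$ and an integer $r$, depending only on $D$ and $\Gamma$ in the case of $r$, such that the following holds when $\mathcal T\subset r\Z$. Let $\Phi$ be a measurable function of pairs that vanishes outside $K^2$ and satisfies $|\Phi|\le1$. Suppose that $|\Phi(z)+\Phi(\sigma_tz)|\le\Delta$ whenever $t\in\mathcal T$ and $\sigma_tz$ is defined. Then
\[
\left|\int\Phi\dd z\right|\le\Delta|K'|^2+\int_{K^2}e^{-N(z)/30}\dd z .
\]
\end{proposition}

\begin{proof}
We divide the proof into three steps.

\step{1}{We remove, one time after another, a measure that is invariant under the switch.}
Let $\varphi$ equal $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and be affine in between. For framed pairs define
\begin{gather*}
\Theta_t(z)=\max_{k\ge1}\max\Big\{\sum_{j=t-k}^{t}c_j(z)-\epsilon_1k,\ \sum_{j=t}^{t+k}c_j(z)-20\epsilon_1k\Big\},\\
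p_t(z)=\varphi\big(1+2\Theta_t(z)/\epsilon_1\big)\,\varphi\big(2d_t(z)/\delta_1-1\big).
\end{gather*}
Put $p_t=0$ for unframed pairs. If $p_t(z)>0$, then $t$ is a $(21\epsilon_1,\delta_1)$-meeting time of $z$, and we set
\[
q_t(z)=p_t(z)\,p_t(\sigma_tz),\qquad\ell_t(z)=\log\big(W(\sigma_tz)/W(z)\big).
\]
Otherwise we set $q_t(z)=0$. By Lemma~\ref{lem:cube}, $\sigma_t$ is an involution of $\{q_t>0\}$. By \eqref{eq:switch}, $|\ell_t|\le C\delta_1\le1$. Also by \eqref{eq:switch}, if $\delta_2$ is small enough, then $q_t(z)=1$ at every $(\epsilon_2,\delta_2)$-meeting time.

Write $\mathcal T=\{t_1<t_2<\cdots\}$. Let $w_1=1$ and, with $t=t_k$,
\begin{equation}\label{eq:rec}
w_{k+1}(z)=w_k(z)-\tfrac14\,q_t(z)\min\big\{w_k(z),\,e^{\ell_t(z)}w_k(\sigma_tz)\big\}.
\end{equation}
The function $(w_k-w_{k+1})W$ is $\sigma_t$-invariant. By \eqref{eq:area}, so is the measure $(w_k-w_{k+1})\dd z$. Hence
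\[
\int\Phi\,(w_k-w_{k+1})\dd z=\frac12\int(\Phi+\Phi\circ\sigma_t)(w_k-w_{k+1})\dd z .
\]
The last integrand vanishes outside $K'^2$. Summing over $k$, and writing $w$ for the final function, we obtain
\begin{equation}\label{eq:rest}
\left|\int\Phi\dd z\right|\le\Delta|K'|^2+\int_{K^2}w\dd z .
\end{equation}

\step{2}{We show that a switch has exponentially small influence on earlier times.}
Fix $t=t_k$ and $z$ with $q_t(z)>0$. Let $T$ be the set of $(22\epsilon_1,2\delta_1)$-meeting times of $z$ in $\mathcal T\cap[1,t]$, and let $\mathcal Z=\{z^S:S\subset T\}$. Then $t\in T$. By Lemma~\ref{lem:cube}, the switches at times in $T$ act on $\mathcal Z$ and commute.

If $s\in\mathcal T\setminus T$ and $s<t$, then $p_s=0$ on $\mathcal Z$. Indeed, by \eqref{eq:switch}, passing from $z^S$ to $z$ changes each cost by at most $C\delta_1$. It changes $d_s$ by at most $C\delta_1\kappa^{-r/10}$, which is at most $\delta_1$ if $r$ is large. So $p_s(z^S)>0$ would force $s\in T$.

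Now let $s\in T$, $s<t$ and $z'\in\mathcal Z$. We claim that
\begin{equation}\label{eq:infl}
|p_s(\sigma_tz')-p_s(z')|+|\ell_s(\sigma_tz')-\ell_s(z')|\le C\kappa^{-(t-s)/20},
\end{equation}
where $\ell_s$ is defined on $\mathcal Z$ by the same formula as before.

The difference of the values of $\ell_s$ is a sum over $j$ of mixed second differences of $\log J_j$. By \eqref{eq:switch}, applied to single switches, each is at most $C\delta_1\min\{\kappa^{-|j-s|/10},\kappa^{-|j-t|/10}\}$. This gives the bound for $\ell_s$.

For $p_s$, note that $\sigma_t$ changes $d_s$, the backward sums in $\Theta_s$, and the forward sums of length $k'\le(t-s)/2$, by at most $C\delta_1\kappa^{-(t-s)/20}$. It remains to see that the longer forward sums play no role. We have $\Theta_t(z)<0$, and all switches take place at times at most $t$. So every element of $\mathcal Z$ satisfies
\[
\sum_{j=s}^tc_j\le2\epsilon_1(t-s),\qquad\sum_{j=t}^{t+i}c_j\le20\epsilon_1i+C\delta_1\quad(i\ge1).
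\]
For $k'>(t-s)/2$ this gives $\sum_{j=s}^{s+k'}c_j-20\epsilon_1k'\le-\epsilon_1$. Such terms do not affect $p_s$, and \eqref{eq:infl} is proved.

The constant in \eqref{eq:infl} is a fixed power of $\kappa$. So we can choose $r$, depending only on $D$ and $\Gamma$, such that for $s=t_i\in T$ with $i<k$,
\begin{equation}\label{eq:infl2}
|q_s(\sigma_tz')-q_s(z')|+|\ell_s(\sigma_tz')-\ell_s(z')|\le4^{-(k-i)}.
\end{equation}

\step{3}{We show that $w\le e^{-N/30}$.}
Keep $t=t_k$, $z$ and $\mathcal Z$ as above, and let
\[
e_i=\max_{z'\in\mathcal Z}|\log w_i(\sigma_tz')-\log w_i(z')| .
\]
Then $e_1=0$, and $e_{i+1}=e_i$ if $t_i\notin T$. If $s=t_i\in T$ and $i<k$, then \eqref{eq:rec} reads
\[
\log w_{i+1}=\log w_i+\log\Big(1-\tfrac14q_s\min\big\{1,\exp(\ell_s+\log w_i\circ\sigma_s-\log w_i)\big\}\Big).
\]
Since $\sigma_s$ and $\sigma_t$ commute on $\mathcal Z$, \eqref{eq:infl2} gives
\[
e_{i+1}\le e_i+\tfrac13\big(2e_i+4^{-(k-i)}\big)\le2e_i+4^{-(k-i)}.
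\]
Hence $e_k\le1$. Together with $|\ell_t|\le1$, this yields
\[
w_{k+1}(z)\le w_k(z)\big(1-\tfrac14e^{-2}q_t(z)\big)\le w_k(z)\,e^{-q_t(z)/30}.
\]
The proposition now follows from \eqref{eq:rest}.
\end{proof}

\subsection{Abundance of meeting times}

Let $\tau$ be a multiple of $r$, and let $\delta_3$ be small compared with $\delta_2$.

\begin{definition}\label{def:conn}
A \emph{connector} on $[s,s+\tau]$ from $y$ to $x$ is a segment of a framed orbit on this interval with two properties:
\begin{itemize}
\item its first state is within $\delta_3$ of that of $y$ at time $s$, and its last state is within $\delta_3$ of that of $x$ at time $s+\tau$;
\item for every $k\ge1$, its costs at the times of $[s,s+\tau)$ within distance $k$ of $s$ sum to at most $\epsilon_3k$, and the same holds with $s+\tau$ in place of $s$.
\end{itemize}
A time $t$ is an \emph{opportunity} for $z=(x,y)$ if $t-\tau$, $t$ and $t+\tau$ are $\epsilon_3$-good for $z$, and there are connectors on $[t-\tau,t]$ from $y$ to $x$ and on $[t,t+\tau]$ from $x$ to $y$.
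\end{definition}

\begin{proposition}\label{prop:pattern}
There is $c>0$, depending only on $D,\Gamma,\kappa$ and $\tau$, with the following property. Let $\mathcal T\subset r\Z\cap(\tau,n-\tau)$ and $s=\lfloor c\,\#\mathcal T\rfloor$. Let $\mathcal B\subset K^2$ be a measurable set of framed pairs, for each of which at least half of the times in $\mathcal T$ are opportunities. Then
\[
|\{z\in\mathcal B:N(z)\le s\}|\le2\tau\,2^{-s}|K'|^2 .
\]
\end{proposition}

\begin{proof}
For each $z\in\mathcal B$, some residue class modulo $2\tau$ contains at least $\#\mathcal T/4\tau$ opportunities in $\mathcal T$. Fix a class, an orbit $x$ and boundary data $(a,b)$. Let $\mathcal Y$ be the set of $y\in\mathcal O(a,b)$ such that $(x,y)\in\mathcal B$, $N(x,y)\le s$, and this class contains that many opportunities. By \eqref{eq:area}, it suffices to prove
\begin{equation}\label{eq:pat}
\sum_{y\in\mathcal Y}W(y)\le2^{-s}\sum_{y'\in\mathcal O(a,b),\ y'_0\in K'}W(y').
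\end{equation}
We may assume $s\ge1$. Below, only times of $\mathcal T$ in the chosen class are considered.

\step{1}{We modify $y$ so as to create meeting times.}
Let $y\in\mathcal Y$, and let $S$ be a set of $s$ opportunities. For each $t\in S$, replace $y$ on the two cells $[t-\tau,t)$ and $[t,t+\tau)$ by the two connectors. Let $T$ be the set of junctions. The jumps of the states are at most $2\delta_3$.

Each replaced cell has total cost at most $\epsilon_3\tau$, both for $y$ and for the connector. An interval of radius $k\ge\tau$ meets at most $4k/\tau$ cells. Hence the connectors contribute at most $4\epsilon_3k$ to the cost of an interval of radius $k$ centred at a junction. Lemma~\ref{lem:glue} gives an orbit $y^S\in\mathcal O(a,b)$ starting in $K'$.

Call a time \emph{marked} for $y^S$ if it is a $(6\epsilon_3,C\delta_3)$-meeting time of $(x,y^S)$. For a suitable $C$, every $t\in S$ is marked, by \eqref{eq:shadow}. A marked time $t\notin S$ is at distance at least $\tau$ from all replaced cells. By the same count, it is an $(11\epsilon_3,C\delta_3)$-meeting time of $(x,y)$, and so it is counted by $N(x,y)$. Thus $y^S$ has at most $2s$ marked times, and $S$ is among them.

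\step{2}{We count the modifications.}
Let $K_\tau$ denote a large constant depending on $D,\Gamma,\kappa$ and $\tau$. On the replaced cells, the costs of $y$ and of the connectors are at most $\tau$, so the numbers $|\log J_j|$ are bounded. With \eqref{eq:shadow}, this gives $W(y)\le K_\tau^sW(y^S)$.

Given $y'=y^S$, Step 1 leaves at most $\binom{2s}s\le4^s$ choices for $S$. Given also $S$, there are at most $K_\tau^s$ choices for $y$. To see this, record the position of $y$ at each time $t-\tau$, $t\in S$, up to an error $\delta_*\kappa^{-\tau}B^{-2\tau}$. These positions are within distance $1$ of those of $y'$, so there are at most $K_\tau^s$ records. Two orbits with the same $y'$, $S$ and record are within $\delta_*\kappa^{-\dT j/4}$ of each other at every time $j$. They coincide by Lemma~\ref{lem:shadow}, applied to one of them with $\delta=0$.

Each $y\in\mathcal Y$ admits at least $(\#\mathcal T/4\tau s)^s\ge(4\tau c)^{-s}$ sets $S$. Therefore
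\[
(4\tau c)^{-s}\sum_{y\in\mathcal Y}W(y)\le(4K_\tau^2)^s\sum_{y'}W(y').
\]
The choice $c=1/(32\tau K_\tau^2)$ gives \eqref{eq:pat}.
\end{proof}

\section{Quenched decay of correlations}\label{sec:decay}

We return to the random system, and assume (H1)--(H3) and that $\mu$ is hyperbolic. From now on, $C$ and $c$ denote positive constants that may depend on the system and on the parameters already chosen, but not on time.

Embed $M$ isometrically in $\R^D$ with $D>d$. Let $\pr$ be the nearest-point projection on a tubular neighbourhood. Choose a smooth function $\beta\ge0$, compactly supported in it, with $\pr_*(\beta\dd x)=m$. Choose a smooth cut-off $\zeta$, supported in the tubular neighbourhood and equal to $1$ near $M\cup\operatorname{supp}\beta$. Put $K=\operatorname{supp}\beta\cap\pr^{-1}(U)$.

Fix $0<\lambda<\min_i|\lambda_i|$. For a large integer $L$, set
\[
\kappa=e^{\lambda L},\qquad F_j=\zeta\cdot\big(f^L_{\theta^{jL}\omega}\circ\pr\big).
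\]
These maps satisfy the assumptions of Section~\ref{sec:frames}, with $\Gamma$ independent of $L$. Hence \emph{$\epsilon_3$ and $r$ do not depend on $L$}. Orbits that start near $K$ lie in $M$ from time $1$ on. Times now count blocks of $L$ iterates.

The \emph{stationary orbit} $(x_j)_{j\in\Z}$ is the two-sided stationary Markov chain with marginal $\mu$, taken together with its noise. We frame it by the Oseledets splitting, adding the normal space of $M$ to $E^s$. The next proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:cost}
Let $\eta>0$, and let $L$ be large in terms of $\eta$. Then the stationary orbit satisfies $\E c_0\le\eta$. Moreover, choose $x_0$ uniformly in $K$ and $(V,V')$ uniformly in the Grassmannians, independently of each other and of $\omega$. With probability at least $1-Ce^{-cn}$, the orbit on $[0,n]$ is framed by $(V,V')$ and $\sum_{j=0}^nc_j\le\eta n$.
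\end{proposition}

Weak mixing is used only in the following lemma.

\begin{lemma}\label{lem:conn}
Assume \eqref{eq:wm} and $\E c_0\le\epsilon_3/1000$. Then there are integers $h$ and $\tau\in r\mathbb N$, and sets $\mathcal A(\omega),\mathcal A'(\omega)\subset M$ that depend measurably on the noise in the blocks $[-h,\tau+h)$, such that:
\begin{itemize}
\item[(i)] for the stationary orbit, $\PP(x_{-h}\notin\mathcal A)\le1/20$ and $\PP(x_{\tau-h}\notin\mathcal A')\le1/20$;
\item[(ii)] if $x,y$ are framed orbits on $[0,n]$ starting in $K$, $h<s<n-\tau-h$, the time $s$ is $\epsilon_3$-good for $y$, the time $s+\tau$ is $\epsilon_3$-good for $x$, and
\[
y_{s-h}\in\mathcal A(\theta^{sL}\omega),\qquad x_{s+\tau-h}\in\mathcal A'(\theta^{sL}\omega),
\]
then there is a connector on $[s,s+\tau]$ from $y$ to $x$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}, we can choose $h$ and a Borel partition of $M$ into $N_0$ small pieces with the following property. Suppose that two framed orbits are $\epsilon_3$-good at $t$, have the same noise on $[t-h,t+h)$, and lie in the same piece at time $t-h$. Then their states at time $t$ are within $\delta_3$.

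For pieces $\mathsf a,\mathsf b$, consider the following events for the stationary orbit:
\[
A_{\mathsf a}=\{x_{-h}\in\mathsf a,\ 0\text{ is }\epsilon_3\text{-good}\},\qquad
B_{\mathsf b}=\{x_{\tau-h}\in\mathsf b,\ \tau\text{ is }\epsilon_3\text{-good}\}.
\]
Let $\mathcal W$ be the $\sigma$-algebra of the noise in $[-h,\tau+h)$. We claim that
\begin{equation}\label{eq:cov}
\E\big|\PP(A_{\mathsf a}\cap B_{\mathsf b}\mid\mathcal W)-\PP(A_{\mathsf a}\mid\mathcal W)\,\PP(B_{\mathsf b}\mid\mathcal W)\big|
\end{equation}
tends to zero in Ces\`aro mean as $\tau\to\infty$.

Approximate the two indicators in $L^1$ by bounded functions of the orbit and the noise within distance $R$ of the times $0$ and $\tau$. Given $x_{-h}$ and $\mathcal W$, the past before $-h$ and the noise from $\tau+h$ on are independent, so we may integrate them out. Approximating again, we are reduced to finite sums of products $g\,\psi(x_{-h})$ and $g'\phi(x_{\tau-R})$. Here $g,g'$ are bounded and $\mathcal W$-measurable, and $\phi,\psi$ do not depend on $\tau$. Given $\mathcal W$, the point $x_{-h}$ has law $\mu$. So the claim follows from \eqref{eq:wm}.

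Let $\xi=1/(100N_0)$. Choose $\tau\in r\mathbb N$ such that, with probability at least $0.99$, all the conditional covariances in \eqref{eq:cov} are smaller than $\xi^2$ in absolute value. On this event, let $\mathcal A$ be the union of the pieces with $\PP(A_{\mathsf a}\mid\mathcal W)\ge\xi$, and $\mathcal A'$ the union of those with $\PP(B_{\mathsf b}\mid\mathcal W)\ge\xi$. Off this event, let both sets be empty. By the maximal ergodic inequality, a given time fails to be $\epsilon_3$-good with probability at most $6\E c_0/\epsilon_3<0.01$. This proves (i).

If $\mathsf a\subset\mathcal A$ and $\mathsf b\subset\mathcal A'$, then $\PP(A_{\mathsf a}\cap B_{\mathsf b}\mid\mathcal W)>0$. After emptying the sets for a null set of noises, this yields a two-sided framed orbit in $A_{\mathsf a}\cap B_{\mathsf b}$ with the prescribed noise on $[-h,\tau+h)$. Its restriction to $[0,\tau]$ is the connector required in (ii).
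\end{proof}

\begin{proposition}\label{prop:main}
Assume \eqref{eq:wm}, and let $\vartheta\in(0,1]$. For $k\le(1-\vartheta)N$, let
\[
\mathcal D_{k,N}(\omega)=\sup\left|\int\Psi_1\,\phi\circ f^N_\omega\dd m\int\Psi_2\dd m-\int\Psi_2\,\phi\circ f^N_\omega\dd m\int\Psi_1\dd m\right|,\qquad\Psi_i=\psi_i\cdot\chi_i\circ f^k_\omega .
\]
The supremum is over $\phi,\psi_i,\chi_i$ of Lipschitz norm at most $1$, with $\psi_i$ vanishing outside $U$. Then $\E\mathcal D_{k,N}\le Ce^{-cN}$. If $u=d$, the same holds with the supremum taken over all measurable $\phi$ with $|\phi|\le1$.
\end{proposition}

\begin{proof}
Choose $L$ from Proposition~\ref{prop:cost} with $\eta=\epsilon_3\vartheta/(1000r)$. Then choose $h$ and $\tau$ from Lemma~\ref{lem:conn}. We may assume that $N$ is large. Absorbing fewer than $L$ iterates into $\phi$ and $\chi_i$, we may count time in blocks, with $n=\lfloor N/L\rfloor$ and $k'=\lfloor k/L\rfloor$. Let
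\[
\mathcal T=r\Z\cap\big[(1-\tfrac34\vartheta)n,\ (1-\tfrac14\vartheta)n\big].
\]

\step{1}{We apply the cancellation estimate.}
Extend the observables to $\R^D$ by composing with $\pr$ and multiplying by $\zeta$. The quantity to be estimated is $\int\Phi\dd z$, where
\[
\Phi(x,y)=(\beta\psi_1)(x_0)\,\chi_1(x_{k'})\,(\beta\psi_2)(y_0)\,\chi_2(y_{k'})\,\big(\phi(x_n)-\phi(y_n)\big).
\]
A switch at $t\in\mathcal T$ moves the points at times $0$ and $k'$ by at most $Ce^{-cn}$. It exchanges the points at time $n$, up to the same error. So $|\Phi+\Phi\circ\sigma_t|\le Ce^{-cn}$. For every $(V,V')$, Proposition~\ref{prop:cancel} gives
\begin{equation}\label{eq:D}
\mathcal D_{k,N}\le Ce^{-cn}+C\int_{K^2}e^{-N(z)/30}\dd z .
\end{equation}

If $u=d$, the final points are exchanged exactly, so $\phi$ need not be Lipschitz. Indeed, let $x'$ be the orbit that follows $y$ after the switch, and put $v=x'_n-y_n$. Then $v\in V'=\ker P_n(y)$, while $v$ is a chord of $M$ and $\operatorname{ran}P_n(y)=T_{y_n}M$. Hence $|v|\le C\|P_n(y)\|\,|v|^2$. By Lemmas~\ref{lem:green} and~\ref{lem:shadow}, $\|P_n(y)\|\,|v|\le Ce^{-cn}$. Thus $v=0$.

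\step{2}{We show that opportunities are frequent.}
Choose $\omega$, $(V,V')$ and $z\in K^2$ at random. With probability at least $1-Ce^{-cn}$, both orbits are framed and have total cost at most $\eta n$. Then at most $12\eta n/\epsilon_3$ times fail to be $\epsilon_3$-good for $z$. So for at least three quarters of the $t\in\mathcal T$, the times $t-\tau$, $t$ and $t+\tau$ are all good.

By Lemma~\ref{lem:conn}(ii), such a $t$ is an opportunity provided that four events occur. Each asks that \emph{one} orbit lies in $\mathcal A$ or $\mathcal A'$ at a given time. By Lemma~\ref{lem:conn}(i) and Lemma~\ref{lem:ld} in the appendix, each fails for at most $1/16$ of the $t\in\mathcal T$, with probability at least $1-Ce^{-cn}$.

So, outside a set of probability $Ce^{-cn}$, at least half of the times in $\mathcal T$ are opportunities. Apply Proposition~\ref{prop:pattern} for fixed $\omega,V,V'$, and then average \eqref{eq:D}. This proves the proposition.
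\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Suppose that (b) holds. The function $\psi\dd\mu/\mathrm dm$ can be approximated in $L^1(m)$ by Lipschitz functions vanishing outside $U$. So \eqref{eq:b1} implies \eqref{eq:wm}. Now assume (a). Write $\|\cdot\|_*$ for the norm dual to $\|\cdot\|_\Lip$.

\step{1}{We construct the sample measures and estimate \eqref{eq:b1}.}
Fix a Lipschitz probability density $\psi_0$ supported in $U$, and let $\nu_n(\omega)=(f^n_{\theta^{-n}\omega})_*(\psi_0m)$. Put $g=f_{\omega_{-n-1}}$. Then $\nu_{n+1}(\omega)=(f^n_{\theta^{-n}\omega})_*g_*(\psi_0m)$.

For small $e>0$, split $\psi_0=\psi_0'+\psi_0''$, where $\psi_0''=\psi_0\,\varphi(|\det Dg|/e-1)$ and $\varphi$ is the cut-off of Section~\ref{sec:path}. By (H2), $\E\int\psi_0''\dd m\le Ce^s$. On the support of $\psi_0'$ we have $|\det Dg|\ge e$. By the inverse function theorem, $g_*(\psi_0'm)$ has a density that vanishes outside $U$ and has Lipschitz norm at most $Ce^{-p}$, for some $p=p(d)$.

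Take $e$ to be exponentially small in $n$, with a sufficiently small rate. Proposition~\ref{prop:main} with $k=0$ then shows that $\E\|\nu_{n+1}-\nu_n\|_*$ decays exponentially. Hence $\nu_n(\omega)$ converges almost surely to a probability measure $\mu_\omega$, and
\begin{equation}\label{eq:conv}
\E\|\nu_n(\omega)-\mu_\omega\|_*\le C\exp(-cn).
\end{equation}
Equivariance follows from $(f_{\omega_0})_*\nu_n(\omega)=\nu_{n+1}(\theta\omega)$, and $\E\mu_\omega=\mu$ follows from (H3).

Apply Proposition~\ref{prop:main} to $\psi$ and $\psi_0$, and use \eqref{eq:conv}. This shows that the supremum of each quantity in \eqref{eq:b1}, over normalised observables, has exponentially small expectation. If $u=d$, the whole step is valid in the total variation norm, which also gives $\mu_\omega\ll m$.

\step{2}{We estimate \eqref{eq:b2} and conclude.}
The Lipschitz norm of $\psi\cdot\phi\circ f^n_\omega$ grows at most exponentially in $n$. Let $k=k_0n$, with $k_0$ a large integer. By \eqref{eq:conv}, we may replace $\mu_\omega$ and $\mu_{\theta^n\omega}$ in \eqref{eq:b2} by $\nu_k(\omega)$ and $\nu_{k+n}(\theta^n\omega)$, with an exponentially small expected error. The resulting expression is at most $C\mathcal D_{k,k+n}(\theta^{-k}\omega)\|\phi\|_\Lip\|\psi\|_\Lip$. Proposition~\ref{prop:main} applies with $\vartheta=1/(k_0+1)$.

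Let $X_n(\omega)$ be the largest of the three suprema. We have shown that $\E X_n\le Ce^{-cn}$, and $X_n$ is bounded by a constant. With $\gamma=c/4$, the function $C(\omega)=\sup_ne^{\gamma n}X_n(\omega)$ satisfies $\E\,C(\omega)^2\le C\sum_ne^{2\gamma n}\E X_n<\infty$.
\end{proof}

\section{Additive noise}\label{sec:add}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Suppose that \eqref{eq:wm} fails. We construct an invariant linear foliation of dimension $p$ with $u\le p<d$. The theorem then follows from Theorem~\ref{thmA}.

\step{1}{We construct a non-zero continuous pseudo-metric $\varrho$ on $U$ such that}
\begin{equation}\label{eq:harm}
\varrho(x,y)^2=\E\,\varrho(f_{\omega_0}x,f_{\omega_0}y)^2\quad\text{for all }x,y\in U.
\end{equation}
Since \eqref{eq:wm} fails, there are a Lipschitz $\phi$ and a function $\psi\in L^1(U)$ of zero mean with the following property. The kernels
\[
Q_N(x,y)=\frac1N\sum_{n<N}\E\big[\phi(f^n_\omega x)\,\phi(f^n_\omega y)\big]
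\]
have a weak-$*$ limit point $Q\in L^\infty(U^2)$ with $\iint Q(x,y)\psi(x)\psi(y)>0$. The kernel $Q$ is positive semi-definite. Since $f$ is non-singular by (H2), we have $Q(x,y)=\E Q(f_{\omega_0}x,f_{\omega_0}y)$ almost everywhere.

Write $Q=\sum_i\pi_i\otimes\pi_i$ with non-zero $\pi_i$ that are orthogonal in $L^2(U)$. Averaging $Q$ over small cubes shows that $\sum_i\pi_i^2\le\|Q\|_\infty$ almost everywhere. So $\pi=(\pi_i)$ is a bounded map from $U$ to $\ell^2$, and it is not constant.

The maps $x\mapsto\pi(x)\in\ell^2$ and $x\mapsto(\omega\mapsto\pi(f^n_\omega x))\in L^2(\PP;\ell^2)$ have the same Gram kernel. Hence there is a linear isometry $\mathcal U_n$ that takes the first to the second, for almost every $x$. For $n=1$ the second map is continuous, because translation is continuous in $L^2$ and $\nu$ has a bounded density. Applying $\mathcal U_1^*$, we see that $\pi$ has a continuous version. Then $\varrho(x,y)=\|\pi(x)-\pi(y)\|$ satisfies \eqref{eq:harm}.

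For $y\in U$, let $H(y)$ be the space of $v\in\R^d$ such that $\pi$ is constant in the direction $v$ on some neighbourhood of $y$. We record a consequence of \eqref{eq:harm}:
\begin{equation}\label{eq:period}
\text{if }\varrho(y,y_k)=0\text{ and }k(y_k-y)\to v,\text{ then }Df(y)v\in H(y')\text{ for all }y'\in f(y)+O.
\end{equation}
Here $k\to\infty$ along any subsequence. Indeed, \eqref{eq:harm} and continuity give $\pi(f(y_k)+t)=\pi(f(y)+t)$ for all $t\in O$. So $p_k=f(y_k)-f(y)$ is a period of $\pi$ on the open set $f(y)+O$, and $kp_k\to Df(y)v$.

\step{2}{We show that $\dim H\ge u$ at some point.}
Use the setting of Section~\ref{sec:decay}, with $\eta$ small and $x_0$ in the part of $K$ above a ball compactly contained in $U$. By Proposition~\ref{prop:cost}, there are arbitrarily large times $t$, horizons $n>t$ and pairs $(V,V')$ such that $t$ is $\epsilon_*/4$-good for a set of $(\omega,x_0)$ of measure at least $c$.

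On this set $\|P_t\|\le4B$. Using a finite net in the Grassmannian, we pass to a subset $\mathcal E$, still of measure at least $c$, on which $E^s_t$ is as close as we wish to a fixed subspace $V''$. By (H1) and (H2), we may also assume $|\det Df(x_t)|\ge c$ on $\mathcal E$. Truncate the chain at $t$, and use \eqref{eq:R} to make $V''$ its last stable space. Lemma~\ref{lem:shadow} shows that $x$ is framed on $[0,t]$ by $(V,V'')$, and that $t$ is $\epsilon_*/2$-good for this frame.

For small $w\perp V''$, replace $x_t$ by $x_t+w$ and apply Lemma~\ref{lem:shadow} again. We obtain an orbit $x^w$ with
\[
x^w_t-x_t\in w+V'',\qquad|x^w_j-x_j|\le C|w|\kappa^{-(t-j)/4},\qquad W(x)\le2W(x^w).
\]
By uniqueness, $x\mapsto x^w$ is injective for fixed boundary data. By \eqref{eq:area}, for each $\omega$ it therefore maps Lebesgue measure on $\mathcal E$ to at most twice Lebesgue measure.

We claim that $\varrho(x_t,x^w_t)\to0$ in measure on $\mathcal E$ as $t\to\infty$. Let $(\mathbf e_i)$ be the standard basis of $\ell^2$, and put
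\[
\Xi(\omega,y)=\sum_{i\le I}\pi_i(y)\,(\mathcal U_{tL}\mathbf e_i)(\omega).
\]
Then
\begin{gather*}
\int_U\E\|\pi(f^{tL}_\omega y)-\Xi(\omega,y)\|^2\dd y=\sum_{i>I}\|\pi_i\|_{L^2}^2,\\
\|\Xi(\omega,y)-\Xi(\omega,y')\|^2\le\varrho(y,y')^2\sum_{i\le I}\|(\mathcal U_{tL}\mathbf e_i)(\omega)\|^2 .
\end{gather*}
The last sum has expectation $I$. Take $y=\pr x_0$ and $y'=\pr x_0^w$. These points are exponentially close, and both have bounded densities for each $\omega$. Letting first $t\to\infty$ and then $I\to\infty$ proves the claim.

Apply the claim to $w=w_i/k$, where $w_1,\dots,w_u$ is an orthonormal basis of $(V'')^\perp$ and $k$ is any large integer. By a diagonal argument, we find limits $y$ of $x_t$ and $y_{i,k}$ of $x_t^{w_i/k}$, along a sequence on which the $w_i$ also converge. The point $y\in U$ is not critical, and
\[
\varrho(y,y_{i,k})=0,\qquad|y_{i,k}-y|\le C/k .
\]
Moreover, the orthogonal projection of $k(y_{i,k}-y)$ onto the span of the $w_i$ equals $w_i$. Along a subsequence, the vectors $k(y_{i,k}-y)$ thus converge to $u$ linearly independent tangent vectors. By \eqref{eq:period}, $\dim H\ge u$ on $f(y)+O$.

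\step{3}{We conclude the proof.}
Let $p\ge u$ be the maximum of $\dim H$, and let $\mathcal V$ be the set where it is attained. Since $H(y')\supset H(y)$ for $y'$ near $y$, the set $\mathcal V$ is open and $H$ is locally constant on it. By \eqref{eq:period} and the maximality of $p$, the field $H$ on $\mathcal V$ is an invariant linear foliation. It remains to exclude $p=d$.

If $p=d$, then $\pi$ is constant on some ball $X_0$. Let $X_{n+1}$ be the union of the sets $f(x)+O$ over the non-critical points $x\in X_n$. Suppose that $\pi$ is constant on the open set $X_n$. By \eqref{eq:period} and the connectedness of $O$, it is constant on each of these sets $f(x)+O$. By \eqref{eq:harm}, the constants agree. So $\pi$ is constant on every $X_n$.

For a non-critical $x\in X_0$ we have $\mathsf P^n(x,X_n)=1$. By (H3), $\inf_{y\in U}\mathsf P^n(y,X_n)\to1$. Iterating \eqref{eq:harm} gives $\varrho\equiv0$, contrary to Step 1.
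\end{proof}

\begin{proof}[Proof of Corollaries~\ref{corC} and~\ref{corD}]
Consider first the circle map $g_{\omega_0}=f+\omega_0$. Hypothesis (H2) holds for $s<1$. By Doeblin's theorem \cite[Chapter V, \S5]{Do}, a chain with bounded transition densities and a unique stationary measure converges uniformly in total variation, up to a cyclic decomposition. Here $x\mapsto\mathsf P(x,\cdot)$ is continuous in total variation, so the cyclic components of $\mu$ have disjoint supports. The support of $\mu$ is connected, so there is only one component, and (H3) holds. Theorems~\ref{thmB} and~\ref{thmA} apply with $u=d=1$.

For $f_{\omega_0}(x)=f(x+\omega_0)$ we have $f^n_\omega(x)=f(g^{n-1}_{\theta\omega}(x+\omega_0))$. The stationary measures of the two systems correspond under $\mu\mapsto\mu*\nu$. This preserves uniqueness, connectedness of the support and the exponent. Total variation estimates are preserved by $f_*$, so they pass from $g_\omega$ to $f_\omega$. This proves Corollary~\ref{corC}.

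For the H\'enon map, modify $f$ away from $\overline U$ so that it acts on a large torus. Since $|\det Df|=|b|$ on $U$, hypothesis (H2) holds and $\lambda_2=\log|b|-\lambda_1<0$. Suppose that $H$ is an invariant linear foliation of dimension one. Then $Df\cdot H$ is locally constant. The direction of $Df\cdot(1,h)=(h-2ax,\,b)$ varies with $x$, so $H$ must be vertical everywhere. But $Df\cdot(0,1)=(1,0)$ is horizontal, a contradiction. Theorem~\ref{thmB} now gives Corollary~\ref{corD}.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:cost}}\label{app}

We begin with two lemmas. In them, $x_n=f^n_\omega(x_0)$, where $x_0$ is independent of $\omega$ and has a bounded density on $U$. We say that a sequence of events holds \emph{with high probability} if the complements have probability at most $Ce^{-cn}$.

\begin{lemma}\label{lem:ld}
Let $g$ be a function of $(x_0,\omega_0,\dots,\omega_{h-1})$ with $\int_U\E e^{s|g|}\dd m<\infty$ for some $s>0$. Let $\bar g$ be its mean when $x_0$ has law $\mu$. Fix $p\ge1$ and $\eta>0$, and let $g_k$ be the translate of $g$ to time $kp$. Then $|\sum_{k<n}g_k-n\bar g|\le\eta n$ with high probability.
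\end{lemma}

\begin{proof}
Split the indices into residue classes modulo a large integer $R$. Condition on everything up to the end of the window of $g_{k-R}$. The law of $x_{kp}$ is then of the form $\mathsf P^{Rp-h}(x,\cdot)$. It has a bounded density by (H1), and it is close to $\mu$ by (H3). So $g_k$ has a bounded conditional exponential moment, and its conditional mean is within $\eta/2$ of $\bar g$. Apply the exponential Chebyshev inequality in each class.
\end{proof}

By (H1), (H2) and H\"older's inequality, the lemma applies to the logarithm of any singular value of $Df^L_\omega(x_0)$. Let $\Lambda=\lambda_1+\dots+\lambda_u$, and let $\mathbf B^n=\wedge^uDf^n_\omega(x_0)$.

\begin{lemma}\label{lem:lower}
For every $\eta>0$, $\log\|\mathbf B^n\|\ge n(\Lambda-\eta)$ with high probability.
\end{lemma}

\begin{proof}
The convergence in (H3) is necessarily geometric. For fixed $\epsilon>0$, the law of $x_{\lfloor\epsilon n\rfloor}$ is therefore exponentially close to $\mu$. By Lemma~\ref{lem:ld}, the first $\lfloor\epsilon n\rfloor$ factors change $\log\|\mathbf B^n\|$ by at most $C\epsilon n$ with high probability, where $C$ does not depend on $\epsilon$. So we may assume that $x_0$ has law $\mu$.

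\step{1}{We remove the non-random slow subspace.}
The top exponent $\Lambda$ of $\mathbf B^n$ is simple. Let $S(\omega,x)\subset\wedge^uT_xM$ be the Oseledets hyperplane of slower growth. Put $\mathsf h(x,v)=\PP(v\in S(\omega,x))$ and $N_x=\{v:\mathsf h(x,v)=1\}$, a proper subspace. By Fubini's theorem, $\mathbf B^1N_{x_0}\subset N_{x_1}$ almost surely. Since $\mathbf B^1$ is invertible and the chain is stationary, equality holds.

The function $\mathsf h(x,\cdot)$ is upper semi-continuous on the projective space of the quotient by $N_x$. Hence $\bar{\mathsf h}(x)=\max_{v\notin N_x}\mathsf h(x,v)<1$. For $v\notin N_{x_0}$, the martingale $\mathsf h(x_n,\mathbf B^nv)$ converges to the indicator of $\{v\in S\}$, and it is bounded by $\bar{\mathsf h}(x_n)$. By recurrence, $\liminf\bar{\mathsf h}(x_n)<1$. So the limit is $0$, and $\mathsf h(x,v)=0$ for $\mu$-almost every $x$ and all $v\notin N_x$.

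Write $|v|_x=\dist(v,N_x)$. By Dini's theorem, for $\mu$-almost every $x$,
\begin{equation}\label{eq:dini}
\sup_{|v|_x=1}\PP\big(\dist(v,S(\omega,x))\le a\big)\to0\quad\text{as }a\to0 .
\end{equation}

\step{2}{We estimate the growth in the quotient.}
Let $r_L$ be the expansion of $\mathbf B^L$ on the line $\wedge^uT_{x_0}M/S$. Then $L^{-1}\log r_L\to\Lambda$ almost surely, and $|\mathbf B^Lv|_{x_L}\ge r_L\dist(v,S)$. For $v\notin N_{x_0}$ we also have
\[
Y(v):=\Big(\Lambda-\frac1L\log\frac{|\mathbf B^Lv|_{x_L}}{|v|_{x_0}}\Big)^+\le Y^*:=\Lambda+\frac1L\log^+\|(\mathbf B^L)^{-1}\| .
\]
The variables $Y^*$ are uniformly integrable in $L$, being dominated by Birkhoff averages of an integrable function. With \eqref{eq:dini}, this shows that $Z_L(x_0)=\sup_v\E[Y(v)\mid x_0]$ tends to $0$ in $L^1(\mu)$.

Fix $L$ with $\int Z_L\dd\mu<\eta/4$. Then fix $R$ with $\E[Y^*\mathbf 1_{Y^*>R}]<\eta/4$. Follow a unit vector $v\perp N_{x_0}$, and let $Y_k$ and $Y_k^*$ be the values of $Y$ and $Y^*$ in the $k$-th block of length $L$. Let $\mathcal F_k$ be the past of this block. Then
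\[
Y_k\le\big(Y_k\wedge R-\E[Y_k\wedge R\mid\mathcal F_k]\big)+Z_L(x_{kL})\wedge R+Y_k^*\mathbf 1_{Y^*_k>R}.
\]
Apply Azuma's inequality to the first terms and Lemma~\ref{lem:ld} to the others. With high probability, $\sum_{k<n}Y_k\le3\eta n/4$. This proves the lemma along multiples of $L$. The other times follow, since $\|\mathbf B^1\|$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}]
For the stationary orbit, Oseledets' theorem and the choice of $\lambda$ give $c_0\to0$ almost surely as $L\to\infty$. The convergence holds in $L^1$, by the uniform integrability used above.

\step{1}{We bound the total cost by the weight.}
Consider a framed orbit on $[0,n]$. Let $\mathsf s_1(A)\ge\mathsf s_2(A)\ge\cdots$ denote singular values. Let $J'_j$ be the absolute value of the determinant of the map $\R^D/E^s_j\to\R^D/E^s_{j+1}$ induced by $A_j$. For $j<n$, the numbers
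\[
g_j=\log\big(\|\wedge^uA_j\|/J_j\big),\qquad g'_j=\log\big(\|\wedge^uA_j\|/J'_j\big)
\]
are non-negative. Moreover,
\[
\|(A_j|_{E^u_j})^{-1}\|\le\frac{\|\wedge^{u-1}A_j\|}{J_j}=\frac{e^{g_j}}{\mathsf s_u(A_j)},\qquad
\|A_j|_{E^s_j}\|\le\frac{\|\wedge^{u+1}A_j\|}{J'_j}=e^{g'_j}\,\mathsf s_{u+1}(A_j).
\]
Hence $\lambda Lc_j\le g_j+g'_j+h_j$, where
\[
h_j=\big(\lambda L-\log\mathsf s_u(A_j)\big)^++\big(\lambda L+\log\mathsf s_{u+1}(A_j)\big)^+ .
\]
At the last time, $\lambda Lc_n\le\log\|P_n\|\le-\log J_n$.

Put $X=\sum_{j<n}\log\|\wedge^uA_j\|+\log W$. Then $\sum_{j<n}g_j-\log J_n=X$. The natural map $V\to\R^D/E^s_0$ does not expand, so $\prod_jJ'_j\ge1/W$ and $\sum_{j<n}g'_j\le X$. Therefore
\begin{equation}\label{eq:total}
\lambda L\sum_{j=0}^nc_j\le2X+\sum_{j<n}h_j .
\end{equation}

\step{2}{We estimate the right-hand side of \eqref{eq:total}.}
For $j\ge1$, the non-zero singular values of $A_j$ are those of $Df^L_{\theta^{jL}\omega}(x_j)$. For $j=0$, the same is true up to bounded factors. As $L\to\infty$, the stationary means of $\log\|\wedge^uA_j\|$ and $h_j$ are $L\Lambda+o(L)$ and $o(L)$. Let $\eta'>0$ and let $L$ be large. By Lemmas~\ref{lem:ld} and~\ref{lem:lower}, with high probability,
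\[
\sum_{j<n}\log\|\wedge^uA_j\|\le nL(\Lambda+\eta'),\qquad\sum_{j<n}h_j\le nL\eta',\qquad\log\|\wedge^uA^{0,n}\|\ge nL(\Lambda-\eta').
\]

Realise $V$ and $(V')^\perp$ as the ranges of independent standard Gaussian $D\times u$ matrices $Y$ and $Y'$. Then
\[
W=\frac{|\wedge^uY|\,|\wedge^uY'|}{|\det(Y'^{\mathsf T}A^{0,n}Y)|}.
\]
The determinant is multilinear in the $2u$ columns, and its coefficients are, up to sign, the $u\times u$ minors of $A^{0,n}$. For a standard Gaussian vector $\xi$ we have $\E|\langle a,\xi\rangle|^{-1/2}=C|a|^{-1/2}$. Integrate one column at a time, each time retaining the coordinate that contains the largest minor. With the Cauchy--Schwarz inequality, this gives
\[
\E_{V,V'}W^{1/4}\le C\|\wedge^uA^{0,n}\|^{-1/4}.
\]
So, with high probability, the orbit is framed and $\log W\le-nL(\Lambda-2\eta')$. Then \eqref{eq:total} yields $\sum_jc_j\le7\eta'n/\lambda$. Taking $\eta'=\lambda\eta/7$ completes the proof.
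\end{proof}

\end{document}
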